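\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\chib}{\overline{\chi}}

\title{Sub-Weyl Bounds for Dihedral $L$-functions Twisted by Characters of Prime Conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $L(1/2+it,f\otimes\chi)\ll q^{1/3-1/480+\eps}$ for every character $\chi$ of prime conductor $q$, when $f$ is a weight one cusp form with projective image $(\Z/2\Z)^2$ and $q$ splits in the associated biquadratic field. The same exponent holds for central values of quadratic twists of certain CM forms of weight two. We also beat the Weyl exponent for prime twists of the convolution of such a weight one form with an arbitrary cusp form.
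\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $f$ be a fixed newform and $\chi$ a primitive Dirichlet character of large conductor $q$. The convexity bound for $L(1/2,f\otimes\chi)$ is $q^{1/2+\eps}$. Bykovskii \cite{By} and Blomer and Harcos \cite{BH} lowered it to $q^{3/8+\eps}$ for all $\chi$. When $\chi$ is quadratic and $f$ has trivial nebentypus, Conrey and Iwaniec \cite{CI} obtained the Weyl bound
\begin{equation}\label{weyl}
L(1/2,f\otimes\chi)\ll q^{1/3+\eps}
\end{equation}
from a cubic moment. Petrow \cite{P} found a Motohashi formula for this moment and used it to extend \eqref{weyl} to small weights, including weight two. The cubic moment has since given hybrid bounds \cite{Y}, the Weyl bound for all Dirichlet $L$-functions \cite{PY1,PY2}, and the Weyl bound for finite order Hecke characters of cube-free conductor \cite{N}.

These moment estimates are of Lindel\"of strength on average, so they cannot be sharpened to beat \eqref{weyl} by a power. The known sub-Weyl bounds rely on cutting the conductor into pieces of convenient sizes. They include those of Mili\'cevi\'c \cite{M} and Ghosh and Mallesham \cite{GhM} for high prime powers, of Irving \cite{I} for smooth moduli, and of Holowinsky, Munshi, Sharma and Streipel \cite{HMSS} for $\GL_2$ in the $t$-aspect. For prime $q$ we know of no earlier sub-Weyl bound for an individual $L$-function of degree one or two.

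In this paper we prove such a bound for a class of dihedral forms. All $L$-functions are normalized to have center $1/2$, and twists are twists of automorphic representations.

\begin{theorem}\label{main}
Let $f$ be the newform attached to a Hecke character of a quadratic field $F$. Let $\nu$ be the character of a quadratic field $F'\neq F$. Let $q$ be a prime which splits in both $F$ and $F'$, and let $\chi$ be a non-trivial character modulo $q$.
\begin{enumerate}
\item[(a)] If $f\otimes\nu=f$, then for every real $t$ we have
\[
L(1/2+it,f\otimes\chi)\ll_{f,t,\eps}q^{53/160+\eps}.
\]
\item[(b)] If $\nu$ is the nebentypus of $f$ and $\chi$ is quadratic, then the same bound holds at $t=0$.
\end{enumerate}
\end{theorem}

Note that $53/160=1/3-1/480$. The idea is that $q$ has four prime factors in the biquadratic field $FF'$, and four factors are enough to pass the Weyl exponent.

\begin{theorem}\label{quartic}
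Let $K$ be a number field of degree four, $q$ a prime which splits completely in $K$, and $\chi$ a non-trivial character modulo $q$. Let $\psi$ be a unitary Hecke character of $K$ and $\pi$ a unitary cuspidal automorphic representation of $\GL_2$ over $K$. Then
\[
L(1/2,\psi\cdot\chi\circ\N)\ll_{K,\psi,\eps}q^{53/80+\eps},\qquad
L(1/2,\pi\otimes\chi\circ\N)\ll_{K,\pi,\eps}q^{53/40+\eps}.
\]
\end{theorem}

In general a bound after base change controls only a product of different $L$-values. Under the hypotheses of Theorem \ref{main} the factors have the same absolute value. Indeed, write $L(s,f)=L(s,\psi_0)$ with $\psi_0$ a Hecke character of $F$. Put $K=FF'$ and $\psi=\psi_0\circ\N_{K/F}$. By class field theory,
\begin{equation}\label{square}
L(s,\psi\cdot\chi\circ\N)=L(s,f\otimes\chi)L(s,f\otimes\nu\chi).
\end{equation}
In case (a) the right side is $L(s,f\otimes\chi)^2$. In case (b) we have $f\otimes\nu=\overline f$, so its value at $s=1/2$ is $|L(1/2,f\otimes\chi)|^2$. Theorem \ref{main} therefore follows from Theorem \ref{quartic} applied to $\psi\N^{-it}$.

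Forms with more than one self-twist go back to Hecke \cite{H}. A two-dimensional Artin representation with projective image $(\Z/2\Z)^2$ is unchanged by twisting with any character of that group, which gives the following.

\begin{corollary}\label{cor1}
Let $f$ be a weight one newform whose projective Galois representation cuts out a biquadratic field $K$. For all primes $q$ splitting completely in $K$ and all non-trivial $\chi$ modulo $q$,
\[
L(1/2+it,f\otimes\chi)\ll_{f,t,\eps} q^{53/160+\eps}.
\]
\end{corollary}

Examples are $\eta(12z)^2$ with $q\equiv1\pmod{12}$, and $\eta(8z)\eta(16z)$ with $q\equiv 1\pmod 8$. In weight two the nebentypus is even, so it differs from the character of the CM field, and case (b) applies.

\begin{corollary}\label{cor2}
Let $f$ be a weight two newform with CM by $F$ and non-trivial quadratic nebentypus $\nu$. For all primes $q$ which split in $F$ and satisfy $\nu(q)=1$,
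\[
L\big(1/2,f\otimes(\tfrac{\cdot}{q})\big)\ll_{f,\eps}q^{53/160+\eps}.
\]
\end{corollary}

An example is the form of level $28$ with CM by $\Q(\sqrt{-7})$, for $q\equiv1,9,25\pmod{28}$. The cuspidal case of Theorem \ref{quartic} brings in forms without CM, such as those attached to arbitrary elliptic curves over $\Q$.

\begin{corollary}\label{cor3}
Let $f,q,\chi$ be as in Theorem \ref{main}(a), and let $g$ be any holomorphic or Maass newform. Then
\[
L(1/2+it,g\times f\otimes\chi)\ll_{f,g,t,\eps}q^{2/3-1/240+\eps}.
\]
\end{corollary}

To see this, let $g_K$ be the base change of $g$ to $K$ \cite{L}. As in \eqref{square}, the square of our $L$-function is $L(s,g_K\otimes\psi\cdot\chi\circ\N)$. The representation $g_K$ is either cuspidal or a sum of two Hecke characters, and Theorem \ref{quartic} covers both cases.

These results are unconditional, but they do not improve \eqref{weyl} in general. We obtain nothing for an individual Dirichlet $L$-function, or for the half-integral weight Fourier coefficients of \cite{CI,P}, where no identity like \eqref{square} with equal factors is available. The splitting condition on $q$ is also essential to the proof.

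To prove Theorem \ref{quartic} we write $(q)=\p_0\p_1\p_2\p_3$ and estimate an amplified second moment of level $\p_1\p_2\p_3$. The amplification follows Bykovskii \cite{By} and Fouvry, Kowalski and Michel \cite{FKM1}, in the geometric form of Venkatesh \cite{V}. Leaving $\p_0$ out of the level is analogous to Jutila's short spectral average \cite{J}. Divisors of the conductor of a Hecke character were used earlier by S\"ohne \cite{So}. Weil's bound for the off-diagonal terms would give only the exponent $11/32$ in Theorem \ref{main}. We treat these terms as a bilinear form and bound its norm by a sixth trace moment. Trace methods of this general kind appear for instance in \cite{HR,GM}. The resulting character sums are estimated by the approach of Katz \cite{K} and of \cite{FKM2}.

\section{Standard Initial Steps}\label{initial}

Let $\OO$ be the ring of integers of $K$, and put $K_\infty=K\otimes\R$ and $G=\GL_2(K_\infty)$. For $x$ in $K_\infty$ or $K_\infty^2$, let $|x|$ be the largest of the usual absolute values of its real and complex components. A non-zero element $x$ of a fractional ideal $\mathfrak a$ has $|x|^4\geq\N\mathfrak a$. A packing argument then gives, for all $R>0$,
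\begin{equation}\label{count}
\#\{x\in\mathfrak a:\ 0<|x|\leq R\}\ll R^4/\N\mathfrak a.
\end{equation}
Fix a positive integer $m$. Implied constants may depend on $K$, $m$, $\eps$ and the fixed automorphic data, but never on $q$ or $\chi$. We may assume that $q$ is large. Write $q\OO=\p_0\p_1\p_2\p_3$, identify each $\OO/\p_i$ with $\F_q$, and put $\chi_i(\alpha)=\chi(\alpha\bmod\p_i)$.

A \emph{lattice} is a finitely generated $\OO$-module $\Lambda$ spanning the space $K^2$ of row vectors. A \emph{marking} of $\Lambda$ consists of an isomorphism $\iota:\Lambda/m\Lambda\to(\OO/m)^2$ and a line in $\Lambda/\p_i\Lambda$ for each of $i=1,2,3$. Let $\X$ be the set of marked lattices. The group $\GL_2(K)$ acts freely on $\X\times G$ by
\[
(x,g)\mapsto(x\delta,\delta^{-1}g).
\]
Let $\Y$ be the quotient, with the measure induced by counting measure and Haar measure.

Forgetting the marking and forming $\Lambda g$ maps $\Y$ onto the space $\Y_0$ of $\OO$-lattices in $K_\infty^2$, with fibers of size $O(q^3)$. The space $\Y_0$ is a finite union of arithmetic quotients of $G$ and does not depend on $q$. We use the number field form of Siegel's mean value theorem.

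\begin{lemma}[Siegel, Weil]\label{siegel}
The set $\Y_0(D)$ of lattices with covolume in $[D,2D]$ has finite measure, independent of $D$. For every measurable function $\Psi\geq0$ on $K_\infty^2$ we have
\[
\int_{\Y_0(D)}\sum_{0\neq v\in\Lambda}\Psi(v)\,d\Lambda\ll\frac1D\int_{K_\infty^2}\Psi(v)\,dv.
\]
\end{lemma}

\begin{proof}
See \cite{W} for fixed covolume, and rescale by positive real numbers.
\end{proof}

We now define the amplifier. Set
\[
L=q^{7/20}.
\]
Consider the prime ideals of norm in $[L,2L]$ which have a generator $\ell\equiv1\pmod m$. By the unit theorem we may choose $\ell$ with $|\ell_v|\asymp L^{1/4}$ at every infinite place $v$. Let $\PP$ contain one such generator for each of these ideals, so that $|\PP|\gg L/\log L$. Let $\xi_\ell$ be complex numbers with $|\xi_\ell|\leq1$.

Suppose given $u=(u_0,u_1,u_2,u_3)\in(\F_q^\times)^4$, an element $\ell\in\PP$, and one of the $\N\ell+1$ lattices $\Lambda'\subset\OO^2$ with $\OO^2/\Lambda'\simeq\OO/\ell$. Let $x(u,\Lambda')\in\X$ be the lattice
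\[
\{(\alpha,\beta)\in\Lambda':\ \alpha\equiv u_0\beta\pmod{\p_0}\},
\]
marked by reduction modulo $m$ and by the lines through $(u_i,1)$ modulo $\p_i$ for $i=1,2,3$. Define
\[
A(x(u,\Lambda'))=\xi_\ell\,\chi(u_0u_1u_2u_3),
\]
and let $A$ vanish on the rest of $\X$. Write $\ba(y)=\operatorname{diag}(y,1)$. Both parts of Theorem \ref{quartic} come from the following inequality.

\begin{proposition}[Amplified Second Moment]\label{amp}
Fix $\kappa\in C_c^\infty(G)$. Let $1\leq Z\leq q^{3/8}$, and let $y\in K_\infty^\times$ satisfy $|y_v|\asymp Z$ for all $v$. Let $\phi_1$ be a continuous function on $\Y$, and put
\[
\phi(x,g)=\int_G\kappa(h)\phi_1(x,gh)\,dh.
\]
Then
\[
\Big|\sum_{x\in\X}A(x)\phi(x,\ba(y))\Big|^2\ll q^{4+\eps}L^2\int_{\mathcal E}|\phi_1|^2,
\]
where $\mathcal E$ is the image in $\Y$ of $\operatorname{supp}A\times\ba(y)\operatorname{supp}\kappa$.
\end{proposition}

To put a function in the required form we use the theorem of Dixmier and Malliavin \cite{DM}. It says that every smooth vector in a Fr\'echet representation of $G$ is a finite sum of vectors $\int_G\kappa(h)h\cdot v\,dh$, with $\kappa\in C_c^\infty(G)$ and $v$ smooth.

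We begin the proof of the proposition here and complete it in section \ref{errors}. Write $\ba=\ba(y)$. By unfolding, the sum over $x$ equals $\int_\Y P\phi_1$, where
\[
P(x,g)=\sum_{\delta\in\GL_2(K)}A(x\delta)\,\kappa(\ba^{-1}\delta^{-1}g)
\]
is supported on $\mathcal E$. By Cauchy--Schwarz it suffices to prove
\begin{equation}\label{goal}
J:=\int_\Y|P|^2\ll q^{4+\eps}L^2.
\end{equation}
Let $\kappa_1(g)=\int_G\overline{\kappa(h)}\kappa(g^{-1}h)\,dh$, a fixed function in $C_c^\infty(G)$. Unfolding again gives
\begin{equation}\label{J}
J=\sum_{\delta\in\GL_2(K)}\kappa_1(\ba^{-1}\delta\ba)\sum_{x\in\X}\overline{A(x)}A(x\delta).
\end{equation}

\section{The Main Terms}\label{mainterms}

In this section we evaluate the inner sum in \eqref{J} and estimate the contribution of integral matrices. Let $\mu=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ have entries in $\p_0^{-1}$, and suppose that $\det\mu$ is a unit at every $\p_i$. If $\mu$ is integral at $\p_i$, set
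\[
C_i(\mu)=\sum_{u\in\F_q}\chib(u)\chi_i(au+c)\chib_i(bu+d).
\]
If $\mu$ is not integral at $\p_0$, set
\begin{equation}\label{C0}
C_0(\mu)=\chi_0(-qa)\chib_0(qd).
\end{equation}
Put $C=C_0C_1C_2C_3$. We call a matrix \emph{monomial} if it is diagonal or anti-diagonal.

\begin{lemma}\label{weil}
Suppose that $\mu$ is integral at $\p_i$. Then $|C_i(\mu)|\leq q$, and $C_i(\mu)\ll q^{1/2}$ unless $\mu$ is monomial modulo $\p_i$.
\end{lemma}

\begin{proof}
The function $(au+c)/(u(bu+d))$ has divisor $[-c/a]+[\infty]-[0]-[-d/b]$ on the projective line, and $-c/a\neq-d/b$. Unless these two points are $0$ and $\infty$ in some order, there is a simple zero or pole, and Weil's bound applies.
\end{proof}

\begin{lemma}\label{local}
We have $J=J_1+J_2$, where
\begin{align*}
J_1&=\sum_{\ell,\ell'\in\PP}\overline{\xi_\ell}\xi_{\ell'}\sum_{(\det\mu)=(\ell\ell')}\kappa_1(\ell^{-1}\ba^{-1}\mu\ba)\,C(\mu),\\
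J_2&=\sum_{\ell\in\PP}|\xi_\ell|^2\,\N\ell\sum_{(\det\mu)=(1)}\kappa_1(\ba^{-1}\mu\ba)\,C(\mu).
\end{align*}
In both sums $\mu$ has entries in $\p_0^{-1}$ and $\mu\equiv1\pmod m$.
\end{lemma}

\begin{proof}
We start with a local observation. Let $\varpi$ be a uniformizer at a prime $\p$, and let $\delta\in\GL_2(K_\p)$. Consider pairs of sublattices $\Lambda_1,\Lambda_2$ of index $\N\p$ in $\OO_\p^2$ with $\Lambda_1\delta=\Lambda_2$. If a pair exists, then $\det\delta$ is a unit, and $\varpi\delta$ is integral because $\varpi\OO_\p^2\subset\Lambda_1$. Assume these two conditions. If $\delta$ is integral, every $\Lambda_1$ occurs. If not, $\varpi\delta$ has rank one modulo $\p$, and $\Lambda_1,\Lambda_2$ must be the preimages of its kernel and its image. This pair does occur, as one sees by reducing to the Smith normal form $\delta=\operatorname{diag}(\varpi^{-1},\varpi)$.

Now fix the elements $\ell$ and $\ell'$ of $\PP$ belonging to $x$ and $x\delta$ in \eqref{J}. The sum over $x$ is $\overline{\xi_\ell}\xi_{\ell'}$ times a product of the following local factors.

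\begin{itemize}
\item Away from $\ell\ell'\p_0$ we need $\delta\in\GL_2(\OO_\p)$, and the markings force $\delta\equiv 1\pmod m$. For $i=1,2,3$ the sum over $u_i$ gives $C_i(\delta)$.
\item At $\p_0$ we need $q\delta$ integral and $\det\delta$ a unit. If $\delta$ is integral, the sum over $u_0$ is again $C_0(\delta)$. Otherwise write $q\delta\equiv\left(\begin{smallmatrix}a'&b'\\c'&d'\end{smallmatrix}\right)\pmod{\p_0}$, so that $a'd'=b'c'$. The kernel and image are spanned by vectors $(u_0,1)$ and $(u_0',1)$ with $u_0u_0'\neq0$ exactly when $a'd'\neq0$. In that case $u_0=-d'/b'$ and $u_0'=a'/b'$, and $\chib(u_0)\chi(u_0')$ agrees with \eqref{C0}.
\item If $\ell\neq\ell'$, the factor at $\ell\ell'$ is $1$ when $\ell\delta$ is integral there with determinant generating $(\ell\ell')$, and is $0$ otherwise. If $\ell=\ell'$, the local observation gives the same answer, plus an extra $\N\ell$ when $\delta\in\GL_2(\OO_\ell)$.
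\end{itemize}

Put $\mu=\ell\delta$, and note that $C(\mu)=C(\delta)$ and $\ell\equiv1\pmod m$. This gives $J_1$. The extra terms give $J_2$.
\end{proof}

Next we separate variables. For $1\leq H\leq L$, let $\mathcal M(H)$ be the set of $\mu$ with entries in $\p_0^{-1}$ such that
\[
|a|,\ |d|,\ |b|/Z,\ |c|Z\ll H^{1/4},\qquad 0\neq\det\mu\in\OO.
\]
We will often use that $H^2\leq q^{7/10}$, so that
\begin{equation}\label{small}
\text{a non-zero element of $\OO$ of norm $O(H^2)$ is prime to $q$.}
\end{equation}
In particular this applies to $\det\mu$. Let $T(H)$ be the supremum of
\begin{equation}\label{T}
\Big|\sum_{\mu\in\mathcal M(H)}\omega_1(a)\omega_2(b)\omega_3(c)\omega_4(d)\,\omega(ad-bc)\,C(\mu)\Big|
\end{equation}
over all functions $\omega_j,\omega$ bounded by $1$.

Choose a fixed $\rho\in C_c^\infty(K_\infty^\times)$ equal to $1$ at all the points $\ell/L^{1/4}$. The function $(g,z)\mapsto\kappa_1(z^{-1}g)\rho(z)$ is smooth and compactly supported on $M_2(K_\infty)\times K_\infty$. Apply Fourier inversion to it at $g=\ba^{-1}\mu\ba/L^{1/4}$ and $z=\ell/L^{1/4}$. This separates $a,b,c,d$ and $\ell$ at bounded cost. The determinant of $\mu$ determines $\ell,\ell'$ up to order, and $\mu\equiv1\pmod m$ is a condition on each entry separately. Treating $J_2$ in the same way, we find
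\begin{equation}\label{JT}
J\ll T(L)+L^2\,T(1).
\end{equation}

\begin{lemma}\label{integral}
The matrices with entries in $\OO$ contribute $O(q^4H^2+q^2H^4+q^{7/2}H^3)$ to \eqref{T}.
\end{lemma}

\begin{proof}
We use \eqref{count} and Lemma \ref{weil}. There are $O(H^2)$ monomial matrices, and each contributes at most $q^4$. By \eqref{small}, each of $a,c,d$ is either zero or prime to $q$. Hence a non-monomial matrix with $c\neq0$ remains non-monomial modulo every $\p_i$, and contributes $O(q^2)$. There are $O(H^4)$ such matrices.

There remain those with $c=0$ and $b\neq0$. If exactly $j$ of the $\p_i$ divide $b$, then $C(\mu)\ll q^{2+j/2}$, and there are $O(H^3Z^4q^{-j})$ matrices. They contribute $O(q^2H^3Z^4)$, and $Z^4\leq q^{3/2}$.
\end{proof}

\section{A Character Sum}\label{charsum}

For $z\in\F_q\setminus\{0,1\}$ define
\[
\KK(z)=q^{-1/2}\sum_{x\in\F_q}\chib(x)\chi(1-x)\chib(1-zx),
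\]
and set $\KK(z)=0$ for $z=0,1,\infty$. If $\mu$ is integral at $\p_i$ and $\p_i\nmid abcd$, the substitution $u=-cx/a$ gives
\begin{equation}\label{CK}
C_i(\mu)=q^{1/2}\chi_i(-a)\chib_i(d)\,\KK\Big(\frac{bc}{ad}\bmod\p_i\Big).
\end{equation}

\begin{lemma}\label{products}
We have $|\KK(z)|\leq2$. Let $s_1,\dots,s_6\in\F_q$, put $s_7=s_1$, and assume that $s_j\neq s_{j+1}$ for all $j$. Suppose that one of the six unordered pairs $\{s_j,s_{j+1}\}$ differs from each of the other five. Then for every $h\in\F_q$,
\[
\sum_{x\in\F_q}e^{2\pi ihx/q}\prod_{j=2,4,6}\KK\Big(\frac{x+s_{j-1}}{x+s_j}\Big)\overline{\KK\Big(\frac{x+s_{j+1}}{x+s_j}\Big)}\ll q^{1/2},
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
We can write
\[
\KK(z)=\chi(-1)q^{-1/2}\sum_{z_1z_2=z}\chib(1-z_1)\chi(1-z_2).
\]
Up to a constant of modulus one, $\KK$ is therefore the trace function of a weight zero twist $\mathcal F$ of the hypergeometric sheaf with characters $(1,1;\chi,\chib)$. These two lists are disjoint because $\chi\neq1$. By \cite[Theorem 8.4.2]{K}, the sheaf $\mathcal F$ is lisse and pure of rank two away from $0,1,\infty$, tame, and geometrically irreducible. In particular $|\KK|\leq2$. Its local monodromies at $0$ and $1$ are non-trivial and unipotent. At $\infty$ the local monodromy is $\chi\oplus\chib$, or a single Jordan block when $\chi=\chib$.

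It follows that $\det\mathcal F$ is geometrically trivial. The geometric monodromy group is irreducible and contains a non-trivial unipotent element, so it is $\mathrm{SL}_2$. None of the three local monodromies is scalar, so $\operatorname{Ad}\mathcal F$ is ramified at each of $0,1,\infty$.

Each of our six factors comes from the pullback of $\mathcal F$ or its dual by a map $x\mapsto(x+s)/(x+s')$. The adjoint of this pullback is ramified exactly at $-s,-s',\infty$. Call the six sheaves $\mathcal F_1,\dots,\mathcal F_6$, where $\mathcal F_1$ belongs to the pair which occurs once. Then $\operatorname{Ad}\mathcal F_1$ is not geometrically isomorphic to $\operatorname{Ad}\mathcal F_k$ for any $k>1$.

Let $\mathcal L$ be the Artin--Schreier sheaf of $e^{2\pi ihx/q}$. Let $\mathfrak g$ be the Lie algebra of the geometric monodromy group of $\mathcal F_1\oplus\dots\oplus\mathcal F_6\oplus\mathcal L$. Since $\mathcal L$ has finite monodromy, $\mathfrak g$ is a subalgebra of $\mathfrak{sl}_2^6$ which projects onto every factor. Hence it is semisimple, and each projection is an isomorphism on one simple ideal and vanishes on the others.

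Suppose that the projections to the factors $1$ and $k>1$ used the same ideal. The projections are equivariant for the monodromy group, so we would have $\operatorname{Ad}\mathcal F_1\simeq\operatorname{Ad}\mathcal F_k$, a contradiction. Thus $\mathfrak g$ contains a copy of $\mathfrak{sl}_2$ which acts by the standard representation on $\mathcal F_1$ and trivially on the other summands. Consequently $\mathcal F_1\otimes\dots\otimes\mathcal F_6\otimes\mathcal L$ has no geometric coinvariants.

The rank, the number of singular points and the Swan conductors of this tensor product are absolutely bounded. The estimate now follows from the trace formula, the Euler characteristic formula and Deligne's theorem \cite{D}.
\end{proof}

\section{A Trilinear Inequality}\label{trilinear}

For $n,n'\in\p_0^{-2}$ put
\[
\KK(n,n')=\prod_{i=1}^3\KK(n/n'\bmod\p_i),
\]
where the product is understood to be zero if one of $\p_1,\p_2,\p_3$ divides $nn'$.

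\begin{lemma}\label{tri}
Let $1\leq H\leq L$ and $R\asymp H^{1/2}$. Let $\beta,\beta'$ be functions supported on $\{n\in\p_0^{-2}:|n|\leq R\}$, and let $\omega$ be supported on $\OO\setminus\{0\}$. If all three are bounded by $1$, then
\[
\sum_{n,n'}\beta(n)\beta'(n')\,\omega(n'-n)\,\KK(n,n')\ll q^2H^{10/3}+q^{23/12}H^{11/3}.
\]
\end{lemma}

For comparison, the trivial bound is $q^2H^4$.

\begin{proof}
Fix a real function $w\in C_c^\infty(K_\infty)$ with $w(x)=1$ for $|x|\leq1$. Consider the finite matrix
\[
B(n,n')=w(n/R)\,w(n'/R)\,\omega(n'-n)\,\KK(n,n').
\]
It is block diagonal, with a block $B_\sigma$ of size $O(H^2)$ for each of the $q^2$ classes $\sigma\in\p_0^{-2}/\OO$. By H\"older's inequality our sum is
\begin{equation}\label{holder}
\ll H^2\sum_\sigma\|B_\sigma\|_{\rm op}\leq H^2q^{5/3}\big(\operatorname{tr}(BB^*)^3\big)^{1/6}.
\end{equation}

Expand the trace and write its six indices as $n+s_j$. Here $n\in\p_0^{-2}$, $s_1=s_7=0$, and the $s_j\in\OO$ satisfy $|s_j|\ll R$ and $s_j\neq s_{j+1}$. The values of $\omega$ which appear do not depend on $n$. Therefore
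\begin{equation}\label{trace}
\operatorname{tr}(BB^*)^3\leq\sum_{s_2,\dots,s_6}\Big|\sum_{n\in\p_0^{-2}}w_s\Big(\frac nR\Big)\prod_{j=2,4,6}\KK(n+s_{j-1},n+s_j)\overline{\KK(n+s_{j+1},n+s_j)}\Big|,
\end{equation}
where $w_s(x)=\prod_{j=1}^6w(x+s_j/R)^2$ has bounded support and bounded derivatives.

Suppose first that every pair $\{s_j,s_{j+1}\}$ occurs at least twice. These pairs then form a connected graph with at most three edges, so the $s_j$ take at most four values, one of which is $0$. There are $O(H^6)$ such tuples. By \eqref{count} the sum over $n$ has $O(q^2H^2)$ terms, so these tuples contribute $O(q^2H^8)$.

For each of the other $O(H^{10})$ tuples, some pair occurs exactly once. By \eqref{small}, distinct values $s_j$ remain distinct modulo every $\p_i$. Hence Lemma \ref{products} applies modulo each of $\p_1,\p_2,\p_3$. The product in \eqref{trace} is periodic in $n$ modulo $\mathfrak c=\p_0^{-2}\p_1\p_2\p_3$, an ideal of norm $q$. By the Chinese remainder theorem and Lemma \ref{products}, its sum against any additive character of $\p_0^{-2}/\mathfrak c\simeq\F_q^3$ is $O(q^{3/2})$.

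The trace dual $\mathfrak c^*$ is a fractional ideal of norm $\asymp1/q$. Poisson summation and \eqref{count} show that the sum over $n$ is
\[
\ll\frac{R^4}{q}\,q^{3/2}\sum_{h\in\mathfrak c^*}(1+R|h|)^{-5}
\ll\frac{R^4}{q}\,q^{3/2}\Big(1+\frac{q}{R^4}\Big)\ll q^{3/2}.
\]
Altogether $\operatorname{tr}(BB^*)^3\ll q^2H^8+q^{3/2}H^{10}$. Inserting this in \eqref{holder} proves the lemma.
\end{proof}

\section{The Error Terms and the Bound for Hecke Characters}\label{errors}

\begin{proof}[Proof of Proposition \ref{amp}]
It remains to treat the matrices in \eqref{T} which are not integral at $\p_0$. By \eqref{C0} we may assume that $a$ and $d$ have valuation $-1$ at $\p_0$. Put $n=bc$ and $n'=ad$. Since $n'-n\in\OO$, both $n$ and $n'$ have valuation $-2$ there. In particular they are non-zero, and $|n|,|n'|\ll H^{1/2}$.

Each of $n,n'$ has $O(q^\eps)$ factorizations of the required kind. Indeed, the divisor bound leaves $O(q^\eps)$ choices for the ideal generated by one factor. This ideal has norm at least $1/q$, so by the unit theorem it has $O((\log q)^3)$ generators $x$ with $|x|\ll q$.

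Suppose that $\mu$ is monomial modulo one of $\p_1,\p_2,\p_3$. Then the square of that prime divides $n$ or $n'$. By \eqref{count} there are $O(H^4)$ such pairs $(n,n')$, and $|C(\mu)|\leq q^3$. For all other $\mu$ we have $C(\mu)\ll q^{3/2}$, and there are $O(qH^4)$ pairs for which one of $\p_1,\p_2,\p_3$ divides $nn'$. These two cases together contribute $O(q^{3+\eps}H^4)$.

For the remaining matrices, \eqref{C0} and \eqref{CK} give
\[
C(\mu)=q^{3/2}\,\KK(bc,ad)\,\chi_0(-qa)\chib_0(qd)\prod_{i=1}^3\chi_i(-a)\chib_i(d).
\]
Collect the terms with given $bc$ and $ad$. We obtain $O(q^{3/2+\eps})$ times a sum of the form in Lemma \ref{tri}. Combining this with Lemma \ref{integral},
\[
T(H)\ll q^\eps\big(q^4H^2+q^{7/2}H^{10/3}+q^{41/12}H^{11/3}+q^3H^4\big).
\]
For $H\leq q^{7/20}$ no term exceeds the first, and the third equals the first at $H=q^{7/20}$. So $T(H)\ll q^{4+\eps}H^2$, and \eqref{goal} follows from \eqref{JT}.
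\end{proof}

\begin{proof}[Proof of Theorem \ref{quartic} for Hecke characters]
Fix a Schwartz function $V$ on $K_\infty$ and a function $\lambda$ on $\OO/m$. For $z\in K_\infty^\times$ with all $|z_v|\asymp1/X$, put
\[
S=\sum_{\alpha\in\OO}\lambda(\alpha)\,\chi_0\chi_1\chi_2\chi_3(\alpha)\,V(\alpha z).
\]
We first show that it is enough to prove
\begin{equation}\label{Sbound}
S\ll X^2q^{53/80+\eps}\qquad(1\leq X\leq q^{1/2}).
\end{equation}

Use Tate's integral with a factorizable Schwartz function $\Phi$ on the adeles $\A$ of $K$. At $\p_i$ take $\chi_i$ on the units and zero elsewhere. At the other finite places take the standard functions for $\psi$. At the infinite places take functions whose local integrals do not vanish at $s=1/2$. The choices away from $q$ depend only on $\psi$ and $\chi(-1)$. Since $\Phi(0)=\widehat\Phi(0)=0$, Tate's integral over the idele class group converges for all $s$, and
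\begin{equation}\label{tate}
L(1/2,\psi\cdot\chi\circ\N)\ll\int_{K^\times\backslash\A^\times}\Big|\sum_{\alpha\in K}\Phi(\alpha z)\Big|\,|z|_\A^{1/2}\,d^\times z.
\end{equation}

Every idele class has a representative with finite part in a fixed compact set and $|z_v|\asymp1/X$ at all infinite places, for some $X>0$. After scaling $\alpha$ by a fixed integer, the integrand is $O(X^{-2}|S|)$ for a suitable fixed $m$, with $\lambda$ in a fixed finite set. For $X<1$ it is $O(X)$ by the decay of $V$.

For $X>q^{1/2}$ apply Poisson summation. The component of $\widehat\Phi$ at $\p_i$ is supported on elements $x$ of valuation $-1$, where it equals $\chib_i(qx)$ times a constant of modulus $q^{-1/2}$. Replacing $\alpha$ by $\alpha/q$, we find that the integrand has the same form, with $\chib$ and $q/X$ in place of $\chi$ and $X$. Thus \eqref{Sbound} bounds \eqref{tate} by $q^{53/80+\eps}$.

We now prove \eqref{Sbound}. Put $W(\alpha,\beta)=V(\alpha)\overline{V(\beta)}$ and $\lambda_2(\alpha,\beta)=\lambda(\alpha)\overline{\lambda(\beta)}$. Define a function on $\Y$ by
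\begin{equation}\label{theta}
\phi(x,g)=\sum_v\lambda_2(\iota(v))\,W(zvg),
\end{equation}
where $v$ runs over the vectors of the lattice which span all three marked lines. Take $\xi_\ell=1$ and consider the coefficient of $v=(\alpha,\beta)\in\OO^2$ in $\sum_xA(x)\phi(x,1)$. The sum over each $u_i$ gives $\chi_i(\alpha)\chib_i(\beta)$. For $i=0$ this uses $\sum_{u_0}\chi(u_0)=0$ when $\p_0$ divides $v$. Moreover $v$ lies in all $\N\ell+1$ lattices $\Lambda'$ if $\ell$ divides $v$, and in exactly one otherwise. Let $S_\ell$ be the part of $S$ with $\ell\mid\alpha$. Then
\begin{equation}\label{positive}
\sum_xA(x)\phi(x,1)=\sum_{\ell\in\PP}\big(|S|^2+\N\ell\,|S_\ell|^2\big)\geq|\PP|\,|S|^2.
\end{equation}

Apply the Dixmier--Malliavin theorem to $W$ in the Schwartz space of $K_\infty^2$. It expresses $\phi$ as a finite sum of functions to which Proposition \ref{amp} applies with $y=1$. Each $\phi_1$ is given by \eqref{theta} with another fixed Schwartz function in place of $W$.

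We must estimate $\int_{\mathcal E}|\phi_1|^2$. The lattices underlying $\mathcal E$ are of the form $\Lambda g$, where $\Lambda\subset\OO^2$ has $\wedge^2\Lambda=\ell\p_0$ and $g$ lies in a fixed compact set. They have covolume $\asymp qL$, and their non-zero vectors have length $\gg1$. Put $Y=Xq^\eps$. Up to a negligible error, the sum of $|\phi_1|^2$ over the markings of $\Lambda$ is
\begin{equation}\label{pairs}
\ll\#\{(v,v')\in(\Lambda\setminus\{0\})^2:\ |vg|,|v'g|\leq Y,\ \det(v,v')\in\p_1\p_2\p_3\}.
\end{equation}
For such a pair, $\det(v,v')$ lies in $\ell q\OO$, an ideal of norm at least $Lq^4$. Its own norm is $O(Y^8)=O(q^{4+8\eps})$. It therefore vanishes, and $v,v'$ lie on one $K$-line.

If $v_1g$ is a shortest non-zero lattice vector on a $K$-line, then by packing the line contains $O((Y/|v_1g|)^4)$ of our vectors. Hence \eqref{pairs} is
\[
\ll\sum_{\substack{v\in\Lambda g\\1\ll|v|\leq Y}}\Big(\frac{Y}{|v|}\Big)^8.
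\]
Since $K_\infty^2$ has real dimension eight, Lemma \ref{siegel} gives
\[
\int_{\mathcal E}|\phi_1|^2\ll\frac{Y^8\log q}{qL}.
\]
By \eqref{positive} and Proposition \ref{amp} we conclude that $|\PP|^2|S|^4\ll X^8q^{3+\eps}L$. Therefore
\[
|S|^4\ll X^8q^{3+\eps}/L=X^8q^{53/20+\eps},
\]
which is \eqref{Sbound}.
\end{proof}

This completes the proofs of Theorem \ref{main} and Corollaries \ref{cor1} and \ref{cor2}.

\section{The Case of Cusp Forms}\label{cusp}

Finally we prove the second bound of Theorem \ref{quartic}. Take $m$ divisible by the primes at which $K$ or $\pi$ ramifies and by a set of primes generating the class group. Choose a smooth factorizable vector $\phi_0\in\pi$ as follows. It is spherical away from $m$. At primes dividing $m$ its Kirillov function is the indicator of the units. At infinity its local zeta integrals against $\chi\circ\N$ do not vanish at $s=1/2$. This choice depends only on $\pi$ and $\chi(-1)$.

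For $u\in(\F_q^\times)^4$, lift each $u_i$ to a unit at $\p_i$. Let $h_u\in\GL_2(\A)$ have component
\[
\begin{pmatrix}1&-1/(u_iq)\\0&1/q\end{pmatrix}
\]
at $\p_i$ and be trivial elsewhere. Put
\[
\phi_\chi(g)=q^{-2}\sum_u\chi(u_0u_1u_2u_3)\,\phi_0(gh_u).
\]
Evaluating a Gauss sum shows that the Kirillov function of $\phi_\chi$ at $\p_i$ is supported on elements $y$ of valuation $-1$. There it equals $\chi_i(qy)$ times a constant of modulus one. The Euler factors at $m$ are $O(1)$, so the Hecke integral \cite{JL} gives
\begin{equation}\label{hecke}
L(1/2,\pi\otimes\chi\circ\N)\ll\int_{K^\times\backslash\A^\times}|\phi_\chi(\ba(y))|\,d^\times y.
\end{equation}

Choose representatives $y$ whose finite part lies in a fixed compact set and is a unit away from $m$. We absorb the finite part by replacing $\phi_0$ with one of finitely many translates. After enlarging $m$, all of these are invariant under the principal congruence subgroup of level $m$. We may thus assume that $y\in K_\infty^\times$ with all $|y_v|\asymp Z$, for some $Z>0$.

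To $g_{\rm f}\in\GL_2(\A_{\rm f})$ attach the lattice $\{v\in K^2:vg_{\rm f}\in\widehat\OO^2\}$ and the map $\iota(v)=vg_{\rm f}\bmod m$. In this way $\phi_0$ becomes a bounded $\GL_2(K)$-invariant function $\phi_0(\Lambda,\iota,g)$. The element $h_u$ corresponds to
\[
\Lambda(u)=\{(\alpha,\beta)\in\OO^2:\ \alpha\equiv u_i\beta\pmod{\p_i}\text{ for }i=0,1,2,3\}.
\]
The matrix $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ takes $\Lambda(u)$ to $\Lambda(u^{-1})$. It follows that $|\phi_\chi(\ba(y))|=|\phi'_{\chib}(\ba(1/y))|$, where $\phi'_{\chib}$ is built from a fixed translate of $\phi_0$. So we may assume that $Z\geq1$.

The Fourier expansion of $\phi_\chi(\ba(y))$ is a sum over ideals $\mathfrak n$ of effective length $(q/Z)^4$, with terms of size $|\lambda_\pi(\mathfrak n)|\N\mathfrak n^{-1/2}$. The Rankin--Selberg bound gives $\phi_\chi(\ba(y))\ll q^\eps(q/Z)^2$. The range $Z>q^{3/8}$ therefore contributes $O(q^{5/4+\eps})$ to \eqref{hecke}, which is acceptable.

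Now let $1\leq Z\leq q^{3/8}$. For $x\in\X$, let $\Lambda_x$ be the sublattice of vectors lying in the three marked lines, and put $\phi(x,g)=\phi_0(\Lambda_x,\iota,g)$. For $x=x(u,\Lambda')$ we have $\Lambda_x=\Lambda(u)\cap\Lambda'$. The sum over $\Lambda'$ is thus a Hecke operator, with eigenvalue of modulus $\N\ell^{1/2}|\lambda_\pi(\ell)|$. Choosing $\xi_\ell$ to cancel its argument, we get
\begin{equation}\label{ampcusp}
\sum_xA(x)\phi(x,\ba(y))=q^2\phi_\chi(\ba(y))\sum_{\ell\in\PP}\N\ell^{1/2}|\lambda_\pi(\ell)|.
\end{equation}

The prime number theorem for $\pi\times\widetilde\pi$ in ray classes, which rests on the non-vanishing theorem of \cite{Sh}, gives $\sum_{\ell\in\PP}|\lambda_\pi(\ell)|^2\gg L/\log L$. The symmetric square lift \cite{GJ} and Rankin--Selberg theory give $\sum_{\ell\in\PP}|\lambda_\pi(\ell)|^4\ll L^{1+\eps}$. By H\"older's inequality the last sum in \eqref{ampcusp} is $\gg L^{3/2-\eps}$.

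Apply the Dixmier--Malliavin theorem to the archimedean component of $\phi_0$. Each resulting $\phi_1$ comes from a fixed smooth cusp form and is therefore bounded. The covolumes of the lattices underlying $\mathcal E$ lie within a bounded factor of one another, so $\mathcal E$ has measure $O(q^3)$ by Lemma \ref{siegel}. Proposition \ref{amp} and \eqref{ampcusp} now give
\[
q^4L^3|\phi_\chi(\ba(y))|^2\ll q^{7+\eps}L^2,
\]
that is, $\phi_\chi(\ba(y))\ll q^{53/40+\eps}$. This range of $y$ has measure $O(\log q)$ in \eqref{hecke}, and Theorem \ref{quartic} follows. \qed

\end{document}
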